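\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\HH}{\mathbf H}
\newcommand{\T}{\mathbf T}
\newcommand{\VV}{\mathbf V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Log}{Log}

\title{Modular forms modulo $p^m$:\\ the size of the order of nilpotence of Hecke operators}
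\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a cusp form of weight $k$ and of level $N$ prime to $p$, with coefficients in $\Z_p$, not all divisible by $p$. The radical $J$ of the Hecke algebra acts nilpotently on $f$ modulo $p^m$. We write $g_m(f)$ for the first exponent $g$ with $J^gf\equiv0\pmod{p^m}$.

We determine $g_m(f)$ up to factors which depend only on $p$ and $N$. One always has $g_m(f)\ll m+\sqrt{mk}$, and this is sharp, uniformly in $k$ and $m$. For instance, $g_m(\Delta^d)\asymp m+\sqrt{md}$ whenever $p\nmid d$. The case $p=2$, $N=m=1$ is due to Nicolas and Serre.
\end{abstract}

\section{Introduction}

Consider $\Delta=q\prod_{n\ge1}(1-q^n)^{24}$ as a series with integer coefficients. Let $g_m(\Delta^d)$ be the least $g$ such that all products of $g$ Hecke operators $T_\ell$ ($\ell$ an odd prime) send $\Delta^d$ to $0$ modulo $2^m$. Nicolas and Serre \cite{NS} expressed $g_1$ in terms of binary digits (cf.\ also \cite{GG,Ni}). For odd $d$ their formula gives $\frac12\sqrt d<g_1(\Delta^d)<\frac32\sqrt d$. For general $m$, it only places $g_m(\Delta^d)$ between constant multiples of $m+\sqrt d$ and of $m\sqrt d$. We shall prove that
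\begin{equation}\label{eq:intro}
g_m(\Delta^d)\asymp m+\sqrt{md}\qquad(d\text{ odd},\ m\ge1),
\end{equation}
with absolute constants.

This is a special case of Theorem \ref{thm:main}, which holds for every prime $p$ and every level $N$ prime to $p$, with no hypothesis on residual Galois representations. For any cusp form $f\not\equiv0\pmod p$ of weight $k\ge2$, it gives
\[
g_m(f)\asymp m+h_m(f)\ll m+\sqrt{mk}.
\]
Here $h_m(f)$ is the least weight of the forms whose derivatives suffice to write $f$ modulo $p^m$ (Definition \ref{def:h}). The last bound is attained whenever the filtration $w(f)$, defined in the same place, is comparable with $k$. These are orders of magnitude: we do not obtain an exact formula like that of \cite{NS}, and the constants in our lower bounds are not effective.

For $m=1$, Medvedovsky \cite{Me} obtained bounds $O(k^\alpha)$ with $\alpha<1$ in genus zero, and her computations suggested $\alpha=1/2$ for $p=3$; see also \cite{BS}. Truong \cite{Tr} has proved a square-root upper bound modulo $p$ when the level $p^r$ grows instead of the weight. Modulo $p^m$, Rustom \cite{Ru} compared the weight and nilpotence filtrations. Pan \cite{P2} showed that Hecke operators act locally analytically on overconvergent forms (cf.\ also \cite{CE}); this corresponds to our estimate \eqref{eq:analytic}, which gives $g_m(f)\ll m+k$. Our concern is the true joint dependence on $m$ and $k$.

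The letters $c,C$ denote positive constants which may change from line to line. Unless otherwise stated, they depend only on $p$ and $N$, as do the constants in $\ll$ and $\asymp$. We normalise the $p$-adic valuation by $v(p)=1$, and $\log$ is the real logarithm to base $p$. A linear map between valued spaces \emph{gains} $a$ if it raises all valuations by at least $a$. It \emph{loses at most} $a$ if it gains $-a$.

\section{Preliminaries}

\subsection{The modules $S_k$, $M_k$ and $M'_k$}

For $f=\sum a_nq^n$, put $\nu(f)=\inf v(a_n)$, $\theta f=\sum na_nq^n$ and $Vf=f(q^p)$. Let $S_k$ ($k\ge2$) be the module of cusp forms of weight $k$ on $\Gamma_1(N)$ with $q$-expansion in $\Z_p[[q]]$.

Choose a multiple $N'\ge5$ of $N^2$, prime to $p$, and divisible by $3$ if $p=2$. Let $M_k$ and $M'_k$ be the modules of forms of weight $k$ with $q$-expansion in $\Z_p[[q]]$, on $\Gamma_1(N')$ and on $\Gamma_1(N')\cap\Gamma_0(p^2)$ respectively. Recall that $H^1(X_1(N'),\omega^k)=0$ for $k\ge2$.

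Put $e=p-1$. The Hasse invariant lifts to a form $E\in M_e$ with $E\equiv1\pmod p$; for $p=2$, take the theta series of $x^2+xy+y^2$. The \emph{filtration} of a modular form modulo $p$ is the least weight in which its $q$-expansion occurs.

\subsection{Hecke operators and the order of nilpotence}

Let $\VV$ be the $p$-adic closure of $\Z_p[[q]]\cap\sum_kM_k[1/p]$. This ring contains the $M'_k$ and the Eisenstein series $E_2$, and is stable under $\theta$ and $V$. The polynomial ring $\HH=\Z_p[T_\ell,[\ell]:\ell\nmid N'p]$ acts on it, where $[\ell]$ is $\ell^{k-1}\langle\ell\rangle$ in weight $k$ (cf.\ \cite{K2,Go,S1}). One has $T\theta=\theta\,\tau(T)$, where $\tau$ is the automorphism $T_\ell\mapsto\ell T_\ell$, $[\ell]\mapsto\ell^2[\ell]$ of $\HH$.

Only finitely many maximal ideals of $\HH$ occur in the spaces $M_k/p$ (cf.\ \cite{S2}). Let $J$ be the intersection of these ideals and of their images under the powers of $\tau$. Then $\HH/J$ is finite, $p\in J$ and $\tau(J)=J$.

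\begin{definition}
For $f\in S_k$ and $m\ge1$, the \emph{order of nilpotence} $g_m(f)$ is the least $g$ such that $Tf\equiv0\pmod{p^m}$ for all $T\in J^g$.
\end{definition}

By Chebotarev's theorem, the image of $\HH$ in $\End(S_k)$ contains $T_\ell$ and $\langle\ell\rangle$ for all $\ell\nmid Np$. The image of $J$ is the Jacobson radical of this algebra. So $g_m(f)$ does not depend on $N'$.

\smallskip\noindent\emph{Example.} For $p=2$ and $N=1$, the radical is generated by $2$ and the $T_\ell$. Since $2$ is the trace of the identity of the Galois group, it is a limit of operators $T_\ell$. So the $T_\ell$ alone generate the radical, and we recover the definition of \S1.

\subsection{The valuations $\mu_\eps$ and $\nu_t$}

For $x\in\VV[1/p]$ and $\eps\ge0$, put
\[
\mu_\eps(x)=\inf\{\nu(Tx)-\eps j:\ j\ge0,\ T\in J^j\}.
\]
This is a concave non-increasing function of $\eps$. One has $\mu_0=\nu$ and $\mu_\eps(\theta x)\ge\mu_\eps(x)$.

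Choose decompositions $M_a=EM_{a-e}\oplus B_a$ for $a\ge0$. Following Katz \cite{K1}, the space $W_k$ of $p$-adic forms of weight $k\in\Z$ consists of the series
\[
f=\sum_{a\equiv k\ (\mathrm{mod}\ e)}b_aE^{(k-a)/e},\qquad b_a\in B_a[1/p],\quad b_a\to0,
\]
and this expansion is unique. For $t\ge0$, put $\nu_t(f)=\inf_a(\nu(b_a)-ta)$. This is concave and non-increasing in $t$, and $\nu_0=\nu$. One has $\nu_t(ff')\ge\nu_t(f)+\nu_t(f')$, $\nu_t(Ef)=\nu_t(f)$, and $\nu_t\ge-tk$ on $M_k$. Moreover, for $t>0$,
\begin{equation}\label{eq:filt}
\nu(f)\ge0,\quad\nu_t(f)\ge-A\quad\Longrightarrow\quad f\bmod p\text{ has filtration}\le A/t.
\end{equation}

\begin{lemma}\label{lem:norms}
There is $t_0\in(0,1/2e]$ with the following properties.

{\rm(i)} $\nu_{t_0}(f)\ge-Ck$ for $f\in M'_k$.

{\rm(ii)} $\nu_t(Vf)\ge\nu_{pt}(f)$ for $f\in W_k$ and $t\le t_0$.

{\rm(iii)} $\nu_t(Tf)\ge\nu_t(f)$ for $f\in W_k$, $T\in\HH$ and $t\le1/e$.
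\end{lemma}

\begin{proof}
(i) Let $\mathcal X$ be the regular model \cite{KM} of the curve of level $\Gamma_1(N')\cap\Gamma_0(p^2)$, with special fibre $\sum m_iZ_i$. Let $Z=\sum d_im_iZ_i$ be the vertical part of the divisor of $f$. One of the $d_i$ is $\nu(f)\ge0$. We have $Z\cdot Z_i\le k\deg(\omega|Z_i)$ and $\sum m_i\,Z\cdot Z_i=0$, so $|Z\cdot Z_i|\ll k$. The intersection form is definite modulo the whole fibre, hence $|d_i-d_j|\ll k$.

Thus $f$ lies in $p^{-Ck}H^0(\mathcal X,\omega^k)$. The graded ring $\bigoplus_kH^0(\mathcal X,\omega^k)$ is finitely generated. By the theory of the canonical subgroup \cite{K1,Go}, its generators are overconvergent, that is, have $\nu_t>-\infty$ for small $t>0$. This gives (i).

(ii) For $b\in M_a$ we have $Vb=b^pE^{-a}+px$, with $x$ overconvergent and $\nu(x)\ge0$. By concavity $\nu_t(px)>0$ for small $t$, so $\nu_t(Vb)\ge-pta$. Choose $t_0$ so that this holds for a finite set of generators of $\bigoplus M_a$; it then holds for all $b$. In the same way, $VE/E=1+px$ and its inverse have $\nu_t\ge0$ for small $t$. Now apply $V$ to the expansion of $f$.

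(iii) We have $T_\ell=\ell^{-1}\mathrm{Tr}\circ\alpha^*$, where $\alpha^*$ is the pull-back by the universal $\ell$-isogeny. The Hasse invariant is invariant under such isogenies, so $\alpha^*E=E+pE'$ with $E'$ integral. For $b\in M_a$ and $j\in\Z$, the binomial series gives $T_\ell(bE^j)=\sum_{i\ge0}p^ib'_iE^{j-i}$ with $b'_i\in M_{a+ie}$. The same holds for $[\ell]$, and (iii) follows.
\end{proof}

\subsection{Quasimodular forms}

Put $\cQ_k=\bigoplus_iM'_{k-2i}E_2^i$. Let $\partial=\partial/\partial E_2$, $D=12\partial$ and $\Omega=\theta D$. The operator $12\theta$ maps $\cQ_k$ to $\cQ_{k+2}$, so $\Omega$ preserves $\cQ_k$. One has $D\theta-\theta D=k$ on $\cQ_k$. For $k\ge1$ (cf.\ \cite{KZ}),
\[
\cQ_k[1/p]=\bigoplus_{0\le j<k/2}\theta^jP_{k-2j},\qquad P_a=M'_a[1/p]\ \ (a\ne2),\quad P_2=\cQ_2[1/p].
\]
For $f\in P_{k-2j}$ the commutation relation gives
\begin{equation}\label{eq:casimir}
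D\theta^jf=c_j\theta^{j-1}f\ \ (j\ge1),\qquad\Omega\,\theta^jf=c_j\theta^jf,\qquad\text{with }c_j=j(k-1-j).
\end{equation}

\section{The upper bound: Eisenstein series in two variables}

\subsection{From congruences modulo $p$ to $p$-adic estimates}

\begin{lemma}\label{lem:drop}
There is a constant $C_1$ with the following property. Let $d\ge1$, and suppose that $T\in\HH$ kills $M_a/p$ for all $a\le C_1d$. Then for $t\le1/2e$, the operator $T$ gains $\min(ted,\frac12)$ for $\nu_t$ on every $W_k$.
\end{lemma}

\begin{proof}
Let $Q$ be the power of $p$ with $d<Q\le pd$, and let $Z$ be the divisor $E^Q=0$ on $X_1(N')_{\F_p}$. Supersingular curves and their isogenies can be defined over $\F_{p^2}$, so $\Delta^{p^2-1}$ is invariant modulo $(p,E)$ under isogenies of degree prime to $p$ (cf.\ \cite{S2}). Hence multiplication by $\Delta^{(p^2-1)Q}$ is an $\HH$-linear isomorphism
\[
H^0(Z,\omega^a)\longrightarrow H^0(Z,\omega^{a+12(p^2-1)Q}).
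\]
The map $M_a\to H^0(Z,\omega^a)$ is onto for $a\ge eQ+2$. So if $C_1$ is large enough, $T$ kills $H^0(Z,\omega^a)$ for every $a$. For $b\in M_a$, the reduction of $Tb$ is therefore divisible by $E^Q$. Its quotient by $E^d$ lifts to characteristic $0$, since it has weight $\ge2$ or is a constant multiple of $E$. Thus $TM_a\subset E^dM_{a-ed}+pM_a$.

Let $b\in B_a$, and let $s\ge0$ be the valuation of the component of index $a'$ of $T(bE^j)$. If $a'\le a-ed$, then $s-t(a'-a)\ge ted$. Otherwise $s\ge1$ by what precedes, and $s\ge(a'-a)/e$ by Lemma \ref{lem:norms}(iii). So $s-t(a'-a)\ge s/2\ge\frac12$.
\end{proof}

The elements of a fixed power of $J$ satisfy the hypothesis with $d=1$. So there is $\eps_0\in(0,1]$, which we are free to decrease, such that
\begin{equation}\label{eq:analytic}
\mu_{\eps_0}(f)\ge\nu_{t_0}(f)-1\qquad(f\in W_k).
\end{equation}

\begin{lemma}\label{lem:quasi}
For $x\in\cQ_k$ one has $\mu_{\eps_0}(x)\ge-C(k+1)$.
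\end{lemma}

\begin{proof}
For $x\in M'_k$ this follows from \eqref{eq:analytic} and Lemma \ref{lem:norms}(i). It holds for $x=E_2$, on which $J$ acts by scalars in $p\Z_p$.

In general write $x=\sum\theta^jf_j$ with $f_j\in P_{k-2j}$. Since $c_i-c_j=(i-j)(k-1-i-j)$, the projectors onto the eigenspaces of $\Omega$ are polynomials in $\Omega$ with denominators dividing $k!^2$. Also $D^j\theta^jf_j=j!\,(k-2j)\cdots(k-j-1)f_j$. Hence $k!^4f_j\in\cQ_{k-2j}$. As $v(k!)\le k$, the lemma follows from the first two cases.
\end{proof}

\subsection{The forms $\Delta^{p^{2r}}$}

Let $\cD_n=\Z_p[[q]]\cap p^{-n}\sum_{a\le n}\cQ_a$. One has $\cD_n\cD_{n'}\subset\cD_{n+n'}$. By Lemma \ref{lem:quasi}, $J^{Cn}$ kills $\cD_n$ modulo $p$ for $n\ge1$.

The square root comes from the next lemma. It uses Katz's Eisenstein measure in two variables \cite{K3}, and plays the part which conjugation of level subgroups plays in \cite{Tr}.

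\begin{lemma}\label{lem:eis}
For $Q=p^r$, the series $\Delta^{Q^2}$ is congruent modulo $p$ to an element of $\cD_{CQ}$.
\end{lemma}

\begin{proof}
For a polynomial $\Phi(x,y)$, put $\Sigma(\Phi)=\sum_{d,d'\ge1}\Phi(d,d')q^{dd'}$. If $i<j$ and $i+j$ is odd, then
\[
\Sigma(x^iy^j)=\Sigma(x^jy^i)=\theta^i\sum_{n\ge1}\sigma_{j-i}(n)q^n.
\]
This lies in $\cD_{C(i+j)}$, because the constant term of the Eisenstein series of weight $a=j-i+1$ has valuation $\ge-1-v(2a)$.

Let $P(x)=\prod_{0<i<Q}(1-x^2/i^2)$, and let $x\in\Z$. If $Q\mid x$, then $P(x)\equiv1\pmod p$. If $Q\nmid x$, then $v(P(x))\ge v(Q/x)\ge1$, since $xP(x)/Q=\binom xQ\binom{-x-1}{Q-1}$ is an integer. For $a=3,5$ put
\[
\Phi_a(x,y)=\bigl(P(x)P(y)\bigr)^{p^7}(y/Q)^a.
\]
Modulo $p^7$, its value at $(x,y)\in\Z^2$ is $(y/Q)^a$ if $Q$ divides $x$ and $y$, and $0$ otherwise. Therefore
\[
\Sigma(\Phi_a)\equiv\sum_{n\ge1}\sigma_a(n)q^{nQ^2}\pmod{p^7}.
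\]
The polynomial $\Phi_a$ is even in $x$ and odd in $y$. It has degree $\ll Q$, and its coefficients have valuation $\ge-CQ$. So $\Sigma(\Phi_a)\in\cD_{CQ}$. Since $v(1728)\le6$, the series
\[
\frac{(1+240\,\Sigma(\Phi_3))^3-(1-504\,\Sigma(\Phi_5))^2}{1728}
\]
lies in $\cD_{CQ}$ and is congruent modulo $p$ to $\Delta(q^{Q^2})\equiv\Delta^{Q^2}$.
\end{proof}

\begin{proposition}\label{prop:upper}
If $\eps_0$ is small enough, then $\mu_\eps(f)\ge-Ck\eps^2-1$ for $f\in M_k$ and $0<\eps\le\eps_0$.
\end{proposition}

\begin{proof}
The forms $E$ and $\Delta$ have no common zero on $X_1(N')_{\Z_p}$. Their Koszul complex gives $M_a=EM_{a-e}+\Delta M_{a-12}$ for $a\ge e+14$. So the $q$-expansions of $M_a$ are spanned modulo $p$ by products $\Delta^ib$, with $i\le a/12$ and $b$ of bounded weight. Write $i$ in base $p^2$ and apply Lemma \ref{lem:eis} to each digit. We find that $\Delta^ib$ is congruent to an element of $\cD_n$ with
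\[
n\ll1+\sum_{p^{2r}\le i}p^r\ll1+\sqrt a.
\]
Hence, for each $d\ge1$, the elements of a power of $J$ of exponent $\ll\sqrt d$ satisfy the hypothesis of Lemma \ref{lem:drop}. Taking $t=1/2ed$ and iterating, we get a constant $C_2$ such that
\[
\nu(Tf)\ge\nu_t(Tf)\ge\frac j{C_2\sqrt d}-\frac12-\frac k{2ed}\qquad(T\in J^j).
\]
For $\eps\le1/C_2$, take $d=\lfloor(C_2\eps)^{-2}\rfloor$.
\end{proof}

\section{The spaces $\cF_k$ and their Hecke algebras}

\subsection{The numbers $h_m(f)$ and $w(f)$}

For $f=\sum a_nq^n$, put $f^\flat=\sum_{(n,Np)=1}a_nq^n$. If $f\in S_k$, then $f^\flat\in M'_k$. Define
\[
\cF_k=\bigoplus_{j\ge0,\ k-2j\ge2}\theta^jS^\flat_{k-2j}[1/p]\ \subset\ \cQ_k[1/p].
\]
The map $\theta:\cF_k\to\cF_{k+2}$ preserves $\nu$ and all the $\mu_\eps$, and $D\cF_k\subset\cF_{k-2}$.

Let $d$ run through the positive integers all of whose prime factors divide $Np$. Every $f\in S_k$ decomposes as
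\begin{equation}\label{eq:fd}
f=\sum_df_d(q^d),\qquad f_d=\sum_{(n,Np)=1}a_{dn}q^n=(T_df)^\flat\in\cF_k,
\end{equation}
and $f\mapsto f_d$ commutes with $\HH$. Modulo $p$, the series $f_d$ is the image under $\theta^{p-1}$ of an element of $M_k$. So its filtration is at most $k+p^2$.

\begin{definition}\label{def:h}
Let $f\in S_k$, $f\not\equiv0\pmod p$.

We write $h_m(f)$ for the least $n\equiv k\pmod2$, with $2\le n\le k$, such that every $f_d$ is congruent modulo $p^m$ to an element of $\theta^{(k-n)/2}\cF_n$.

We write $w(f)$ for the largest of the filtrations of the non-zero series $f_d\bmod p$.
\end{definition}

\subsection{The algebras $\T_k$}

Let $\T_k$ be the image of $\HH$ in $\End(\cF_k)$. Over $\overline\Q_p$, the space $\cF_k$ has a basis of eigenforms $\theta^jf^\flat$, with $f$ a normalised newform, and their eigenvalues determine their $q$-expansions. So $\T_k$ is reduced, finite and free over $\Z_p$, with radical $J\T_k$. By Chebotarev's theorem it contains the $T_n$ with $(n,Np)=1$. The pairing $(T,x)\mapsto a_1(Tx)$ therefore gives
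\begin{equation}\label{eq:dual}
\{x\in\cF_k:\nu(x)\ge0\}\simeq\Hom(\T_k,\Z_p).
\end{equation}

Fix the parity of $k$. Restriction along $\theta$ gives surjections $\T_{k+2}\to\T_k$. They are $\HH$-linear if $T\in\HH$ is made to act on $\cF_k$ through $\tau^{-\lfloor k/2\rfloor}(T)$. Put $\T=\varprojlim\T_k$. Let $\mathfrak J$ be its radical, and let $\fa_n$ be the kernel of $\T\to\T_n$.

Let $\widetilde H$ be the completed $H^1$ of the modular curves of tame level $\Gamma_1(N)$ \cite{Em}, with coefficients in a finite extension $L$ of $\Q_p$. Its Hecke algebra $\widetilde\T$ is a complete noetherian semi-local ring, and carries a two-dimensional pseudo-representation of $G_\Q$. Cusp forms of weight $\ge2$ and their cyclotomic twists occur in $\widetilde H$, so $\T$ is a quotient of $\widetilde\T$. We shall use the following theorem of Pan \cite[Cor.~6.3.6]{P1}, extended to all residual representations by Pa\v sk\=unas and Tung \cite[Thm.~7.1]{PT}.\footnote{The latter theorem applies to any closed subspace with a central character which is stable under $\GL_2(\Q_p)$ and the Hecke operators. So the tame level need not be neat.}
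\begin{quote}
$(*)$ If the Galois representation attached to a $\Z_p$-algebra homomorphism $\lambda:\widetilde\T\to L$ is absolutely irreducible, then the $\lambda$-eigenspace of $\widetilde H$ is not zero.
\end{quote}
For $\sigma$ in the commutator subgroup of $G_\Q$, put $T_\sigma=\tr(\sigma)-2\in\widetilde\T$. The representation attached to $\lambda$ is absolutely irreducible if and only if $\lambda(T_\sigma)\ne0$ for some such $\sigma$.

\begin{lemma}\label{lem:point}
Let $\lambda:\T\to L$ satisfy $\lambda(T_\sigma)\ne0$ for some $\sigma$. There is an integer $j\ge1$, depending on $\lambda$, such that $v(\lambda(T))\ge n/j-j$ for all $n$ and all $T\in\fa_n$.
\end{lemma}

\begin{proof}
Let $G=\GL_2(\Z_p)$ and $\Gamma=\Gamma_1(N)$. On admissible Banach representations of $G$, the locally analytic vectors are dense and form an exact functor \cite[Thm.~7.1]{ST}. So by $(*)$ there is a locally analytic $\lambda$-eigenvector $\xi\ne0$ in $\widetilde H$. The centre $\Z_p^\times$ acts on $\xi$ by an algebraic character $\chi$. This character is the same for all points of $\T$, because the $[\ell]$ with $\ell\equiv1\pmod N$ act in $\T$ by a fixed power of $\ell$.

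By Shapiro's lemma, $\widetilde H=H^1(\Gamma,\mathcal C)$, where $\mathcal C$ is the space of continuous functions $G\to L$. Let $Z_1=1+2p\Z_p$ in the centre. The determinant is $\Gamma$-invariant and injective on $Z_1$, so $G\simeq(G/Z_1)\times Z_1$ as a $\Gamma\times Z_1$-space. Hence the $\chi$-eigenspace $\widetilde H_\chi$ is $H^1(\Gamma,\mathcal C_\chi)$. Corestriction from a free subgroup of finite index and rank $s$ gives a continuous $G$-equivariant surjection $\mathcal C_\chi^s\to\widetilde H_\chi$. So $\xi$ is the image of $s$ locally analytic functions.

Let $\mathcal P_n\subset\mathcal C_\chi$ be spanned by the matrix coefficients of those $\mathrm{Sym}^{a-2}\otimes\det^i$, with $a\le n$, which have central character $\chi$. The distance from a locally analytic $\varphi\in\mathcal C_\chi$ to $\mathcal P_n$ decreases exponentially with $n$. To see this, write $1=\sum u_iu'_i$ with $u_i,u'_i$ algebraic functions of central characters $\chi,\chi^{-1}$. Each $u'_i\varphi$ is a locally analytic function on $\mathrm{PGL}_2(\Z_p)$, which the adjoint action embeds as a closed submanifold of $\Z_p^{16}$. Extend this function to $\Z_p^{16}$ and truncate its Mahler expansion, whose coefficients decrease exponentially by Amice's theorem.

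Thus $\xi$ is exponentially close to the image of $H^1(\Gamma,\mathcal P_n)$. By Eichler--Shimura, $\widetilde\T$ acts semisimply on this image, and each system of eigenvalues is Eisenstein or factors through $\T_n$. So if $\widetilde T\in\widetilde\T$ lifts $T\in\fa_n$, then $T_\sigma\widetilde T$ kills this image. This operator has norm $\le1$. Hence $\lambda(T_\sigma)\lambda(T)\xi$ is exponentially small in $n$, uniformly in $T$.
\end{proof}

\begin{proposition}\label{prop:dense}
One has $\fa_n\subset\mathfrak J^{\lfloor cn\rfloor}$.
\end{proposition}

\begin{proof}
Let $A$ be the quotient of $\T$ by a minimal prime. It is a complete local domain, finite over a subring $R=\Z_p[[y_1,\dots,y_s]]$. The points of the $\T_k[1/p]$ are Zariski dense in $\mathrm{Spec}\,\T$, and their Galois representations are absolutely irreducible. So some $T_\sigma$ is non-zero in $A$. Its norm in $R$ has no zero on some compact open ball $\mathcal B\subset(p\Z_p)^s$. Lemma \ref{lem:point} applies to the finitely many points $\lambda$ of $A$ above any $y\in\mathcal B$.

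Let $Y^d+u_1Y^{d-1}+\dots+u_d\in R[Y]$ be the minimal polynomial of the image of $T\in\T$ in $A$. The roots of its specialisation at $y$ are the $\lambda(T)$ with $\lambda$ above $y$. Let $\mathcal B_j$ be the set of $y\in\mathcal B$ such that
\[
v(u_i(y))\ge i(n/j-j)\qquad\text{for all }n,\text{ all }T\in\fa_n\text{ and all }i.
\]
These sets are closed and cover $\mathcal B$. By Baire's theorem one of them contains a ball. After a translation, this ball is $(p^b\Z_p)^s$ with $b\ge1$.

We claim that if $u=\sum r_\alpha y^\alpha\in R$ has valuation $\ge l$ on this ball, then $u\in\mathfrak m_R^{\lfloor l/2b\rfloor}$. Assume $u\neq0$, and put $\delta=\min(v(r_\alpha)+b|\alpha|)$. The reduction of $p^{-\delta}u(p^bz)$ is a non-zero polynomial in $z$ of degree $\le\delta$. Let $z^\alpha$ be one of its monomials of top degree. The finite difference of order $\alpha$ of $p^{-\delta}u(p^bz)$ at $z=0$ is $\alpha!$ times a unit. So $l\le\delta+v(\alpha!)\le2\delta$, which proves the claim.

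Applying the claim to the $u_i$, we see that for large $n$ every $T\in\fa_n$ is integral over $\mathfrak J^{\lfloor cn\rfloor}$ modulo each minimal prime. So it is integral over this ideal in $\T$ \cite[Prop.~1.1.5]{HS}. The ring $\T$ is complete and reduced. By Rees's theorem \cite[Thm.~9.1.2]{HS}, the integral closure of $\mathfrak J^{i+C}$ lies in $\mathfrak J^i$ for all $i$. Decreasing $c$, we obtain the proposition for all $n$.
\end{proof}

\section{The operator $\Omega$}

We bound $\Omega$ on $\cF_k$ uniformly in $k$. The idea is that a Casimir operator can be expressed in terms of Sen's operator $\Theta$; for completed cohomology this is due to \cite{P1,DPS}. We normalise $\Theta$ to be $1$ on the cyclotomic character.

\subsection{The size of Sen's operator}

\begin{lemma}\label{lem:sen}
Let $K$ be a finite extension of $\Q_p$ and let $0<\eps\le1$. Let $\rho$ be a continuous representation of $G_K$ on a finite-dimensional valued $\Q_p$-vector space $W$. If every $\rho(\sigma)-1$ gains $\eps$, then $\Theta$ loses at most $\log(1/\eps)+C$ on $W\otimes\Cp$, where $C$ depends only on $K$.
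\end{lemma}

\begin{proof}
We follow the method of Tate and Sen \cite{Ta,Sen,BC}, but we keep the same generator $\gamma$ at all levels of the tower. In this proof, constants depend only on $K$.

After enlarging $K$, we may assume that $K$ contains the $2p$-th roots of unity, and that its $p$-cyclotomic extension $K_\infty$ is a totally ramified $\Z_p$-extension. Let $K_n$ be its layers and $\gamma$ a generator of its group. By \cite[\S3.1]{Ta}, the different of $K_{n+1}/K_n$ has valuation $1+O(p^{-n})$, and the normalised trace $R_n:\widehat K_\infty\to K_n$ loses at most $Cp^{-n}$.

Let $b$ be the first ramification break of $K_n/K$, which is the same for all $n\ge1$. The different of $K_1/K$ has valuation $(p-1)(b+1)/pe_K$, where $e_K$ is the absolute ramification index. Replacing $K$ by a high layer, we may therefore assume $b/e_K>1/(p-1)$. Then
\begin{equation}\label{eq:break}
\gamma-1\ \text{ gains more than }\ \frac1{p^n(p-1)}\ \text{ on }K_n.
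\end{equation}

We first show that $(\gamma-1)^{-1}$ loses at most $Cp^{-n}$ on $\ker R_n$. Write $K_i=K_{i-1}(\zeta)$ with $\zeta$ a root of unity of $p$-power order. Then $\eta=\gamma(\zeta)/\zeta$ has order $p^i$. The space $K_i\cap\ker R_{i-1}$ is the direct sum of the $\zeta^aK_{i-1}$ for $0<a<p$. The projections $x\mapsto\zeta^aR_{i-1}(\zeta^{-a}x)$ lose at most $Cp^{-i}$. For $x\in K_{i-1}$,
\[
(\gamma-1)(\zeta^ax)=\zeta^a\bigl((\eta^a-1)\gamma x+(\gamma-1)x\bigr).
\]
By \eqref{eq:break}, this has valuation exactly $v(x)+1/p^{i-1}(p-1)$. The assertion follows on writing $x\in\ker R_n$ as $\sum_{i>n}(R_i-R_{i-1})x$.

Let $\mathcal A=\End(W)$, with the operator valuation. Finite extensions of $K_\infty$ contain elements of trace $1$ and of valuation arbitrarily close to $0$. So almost \'etale descent \cite[\S3.2]{BC}, which works in any Banach algebra, gives $U\in\mathcal A\otimes\Cp$ with $v(U-1)\ge\eps/2$ such that the cocycle $U^{-1}\rho(\sigma)\sigma(U)$ is trivial on $G_{K_\infty}$. Its value $u$ at $\gamma$ lies in $\mathcal A\otimes\widehat K_\infty$, and $v(u-1)\ge\eps/2$.

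Choose $n$ with $p^n\ll1/\eps$ such that $R_n$ and $(1-\gamma)^{-1}(1-R_n)$ lose at most $\eps/8$. Suppose that $u=1+u_1+u_2$, with
\[
u_1\in\mathcal A\otimes K_n,\qquad v(u_1)\ge3\eps/8,\qquad v(u_2)\ge a\ge\eps/2;
\]
at the start $u_1=0$. Put $z=(1-\gamma)^{-1}(1-R_n)u_2$. Replacing $U$ by $U(1+z)$ replaces $u$ by
\[
(1+z)^{-1}u\,\gamma(1+z)=1+(u_1+R_nu_2)+u'_2,\qquad v(u'_2)\ge a+\eps/4.
\]
In the limit we get $u\in\mathcal A\otimes K_n$, with $v(u-1)\ge3\eps/8$ and $v(U-1)>0$.

The isometry $U$ conjugates $\Theta$ to $\Log(u\gamma)/\Log\chi_{\rm cyc}(\gamma)$, where $u\gamma$ acts on $W\otimes K_n$ and $\Log$ is the $p$-adic logarithm. By \eqref{eq:break}, $u\gamma-1$ gains $c\eps$. So $\Log(u\gamma)$ gains $\min_{i\ge1}(ic\eps-v(i))\ge\log\eps-C$.
\end{proof}

\subsection{Derivatives with respect to $E_2$}

\begin{proposition}\label{prop:omega}
For $x\in\cF_k$ and $0<\eps\le\eps_0$, one has $\mu_\eps(\Omega x)\ge\mu_\eps(x)-2\log(1/\eps)-C$.
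\end{proposition}

\begin{proof}
Let $\rho:G_\Q\to\GL_2(\T_k[1/p])$ be the product of the representations attached to the eigenforms of $\cF_k$. Its trace and determinant take values in $\T_k$. The representation attached to $\theta^jf^\flat$ has Hodge--Tate weights $j$ and $k-1-j$. So by \eqref{eq:casimir}, the element $\Omega\in\T_k[1/p]$ acts on $\rho\otimes\Cp$ as
\begin{equation}\label{eq:sen}
\Omega=\Theta(k-1-\Theta).
\end{equation}

Fix a finite extension $K/\Q_p$, independent of $k$, on whose Galois group all the residual semisimple representations are trivial. Then $\rho(G_K)$ is a pro-$p$ group with a bounded number $s$ of topological generators. Let $B$ be the $\T_k$-algebra it generates, and let $I\subset B$ be the ideal generated by the $\rho(\sigma)-1$. By the Cayley--Hamilton identity and its polarisation, $B$ is spanned over $\T_k$ by the $2^s$ ordered products of distinct generators. So $B/JB$ has bounded dimension over $\F_p$. The image of $I$ in it is nilpotent. Hence $I^b\subset JB$ for some $b$ independent of $k$.

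Let $G_K$ act on $W=\Hom_{\Z_p}(B,\Q_p)$ by $(\sigma\varphi)(y)=\varphi(y\rho(\sigma))$. Through the trace form, $W$ is a quotient of $\rho\oplus\rho$, so \eqref{eq:sen} holds on $W\otimes\Cp$. Put
\[
\mu(\varphi)=\inf\{v(\varphi(y))-\eps j/b:\ j\ge0,\ y\in I^j\}.
\]
This is $>-\infty$, because Lemma \ref{lem:quasi} gives $J^j\T_k\subset p^{\lfloor\eps_0j\rfloor-C(k)}\T_k$. Every $\sigma-1$ gains $\eps/b$ for $\mu$. By Lemma \ref{lem:sen}, $\Omega$ loses at most $2\log(1/\eps)+C$ for $\mu$.

To $x\in\cF_k$ attach $\varphi_x(y)=a_1(\tr(y)x)$; the map $x\mapsto\varphi_x$ commutes with $\Omega$. Since $\tr(I^j)\subset J^{\lfloor j/b\rfloor}\T_k$, we have $\mu(\varphi_x)\ge\mu_\eps(x)-1$. Since $\tr(B)\supset2\T_k$, we have $\nu(x)\ge\mu(\varphi_x)-1$. Hence
\[
\nu(\Omega x)\ge\mu_\eps(x)-2\log(1/\eps)-C.
\]
Apply this to $Tx$ for $T\in J^j$, noting that $\mu_\eps(Tx)\ge\mu_\eps(x)+\eps j$.
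\end{proof}

By the proposition we can fix $C_3$ and $r_0\ge3$ such that, for $r\ge r_0$, the number $\eps_r=C_3p^{-r/2}$ is at most $\eps_0$ and
\begin{equation}\label{eq:m1}
\mu_{\eps_r}(\Omega x)+r-3\ge\mu_{\eps_r}(x)\qquad(x\in\cF_k).
\end{equation}
By \eqref{eq:casimir}, $\theta^iD^i=\Omega(\Omega-c_1)\cdots(\Omega-c_{i-1})$ on $\cF_k$. Since $\theta$ preserves $\nu$ on these spaces and $v(12^ii!)\le3i$, it follows that
\begin{equation}\label{eq:m2}
\nu(\partial^ix/i!)+ir\ge\mu_{\eps_r}(\Omega x)+r-3\qquad(x\in\cF_k,\ i\ge1).
\end{equation}

\begin{corollary}\label{cor:denom}
Let $x\in\cF_n$ with $\nu(x)\ge0$. Then $x\in p^{-Cn}\cQ_n$, and $\mu_\eps(x)\ge-Cn\eps$ for $0\le\eps\le\eps_0$.
\end{corollary}

\begin{proof}
Let $a\ge0$ be the least integer with $p^ax\in\cQ_n$. By Lemma \ref{lem:quasi} and concavity,
\[
\mu_\eps(x)\ge-(a+Cn)\eps/\eps_0\qquad(0\le\eps\le\eps_0).
\]
Fix $r\ge r_0$ with $\eps_r\le\eps_0/2$. By \eqref{eq:m1} and \eqref{eq:m2}, all the series $\partial^ix/i!$ have valuation $\ge-(a+Cn)/2-rn$. By Taylor's formula, so do the coefficients of $x$ as a polynomial in $E_2$. Thus $a\le(a+Cn)/2+rn$, that is, $a\ll n$.
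\end{proof}

\section{Elimination of $E_2$}

We now replace $E_2$ by an overconvergent approximation. The series $E^*=E_2-pVE_2$ lies in $M'_2$. Put
\[
G_r=\sum_{i=0}^rp^iV^iE^*=E_2-p^{r+1}V^{r+1}E_2.
\]
For small $t$ we have $\nu_t(E^*)\ge-1$. So Lemma \ref{lem:norms}(ii) gives
\begin{equation}\label{eq:centre}
\nu_t(G_{r+1}-G_r)\ge r\qquad\text{for }t\le cp^{-r}.
\end{equation}

Let $X$ be an indeterminate of weight $2$. Embed $\cQ_k[1/p]$ in $\mathcal N_k=\bigoplus_{i\ge0}W_{k-2i}X^i$ by writing $X$ in place of $E_2$. For $x=\sum x_i(X-G_r)^i\in\mathcal N_k$, put
\[
\psi_{t,r}(x)=\min_i\,(\nu_t(x_i)+ir).
\]
This is concave and non-increasing in $t$. For $t=0$, the value is unchanged if one expands in powers of $Y=X-E_2$ instead, with $E_2$ regarded as an element of $W_2$.

By Ramanujan's identities, the operator $\theta$ on the $\cQ_k$ extends to the derivation $\nabla:\mathcal N_k\to\mathcal N_{k+2}$ given by
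\begin{equation}\label{eq:nabla}
\nabla(fY^i)=(\theta f)Y^i+\frac{k-i}{12}fY^{i+1}\qquad(f\in W_{k-2i}).
\end{equation}
One has $\nabla X=(X^2-E_4)/12$. The next lemma is a simple case of the $p$-adic iteration of the Gauss--Manin connection, due to Andreatta and Iovita \cite{AI}.

\begin{lemma}\label{lem:nabla}
For small $t>0$, one has $\psi_{t,3}(\nabla^sx)\ge\psi_{t,3}(x)-C$ for all $k$, all $s\ge0$ and all $x\in\mathcal N_k$.
\end{lemma}

\begin{proof}
The elements $bE^j(X-G_3)^i$, with $b$ in a basis of $B_a$, form an orthogonal basis for every $\psi_{t,3}$. Their valuations $3i-ta$ are affine in $t$. So the best gain of an operator is a concave function of $t$.

Fix $t'>0$ with $\nu_{t'}(G_3)>-\infty$. We have $12\nabla M_a\subset M_{a+2}+XM_a$. By Leibniz's rule, applied first to $bE^j$ and then to $bE^j(X-G_3)^i$, the operator $\nabla$ loses at most $C$ at $t=t'$, uniformly in $k$.

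At $t=0$, the second term of \eqref{eq:nabla} gains $3-v(12)\ge1$, and $\theta^p\equiv E^2\theta\pmod p$. So $\nabla$ gains $0$ and $\nabla^p-E^2\nabla$ gains $1$. By concavity, for small $t$ the operator $\nabla$ loses at most $C$ and $\nabla^p-E^2\nabla$ gains $0$. Then
\[
\psi_{t,3}(\nabla^{s+p}x)\ge\min\bigl(\psi_{t,3}(\nabla^{s+1}x),\,\psi_{t,3}(\nabla^sx)\bigr),
\]
and induction reduces the lemma to the case $s<p$.
\end{proof}

\begin{proposition}\label{prop:elim}
Let $x\in\cF_n$ with $\nu(x)\ge0$, let $y=\theta^sx$ with $s\ge0$, and let $r\ge r_0$. If $\mu_{\eps_r}(\Omega y)+r\ge4$, then the filtration of $y\bmod p$ is $\ll np^{r/2}$.
\end{proposition}

\begin{proof}
For $j\ge3$, put $t_j=cp^{-j}$, with $c$ small enough for \eqref{eq:centre} and Lemmas \ref{lem:norms} and \ref{lem:nabla}. Put $\Psi_j=\psi_{t_j,j}(y)$. By Corollary \ref{cor:denom} and Lemma \ref{lem:norms}(i), $\psi_{t_3,3}(x)\ge-Cn$. So $\Psi_3\ge-Cn$ by Lemma \ref{lem:nabla}. By \eqref{eq:centre},
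\[
\Psi_{j+1}\ge\psi_{t_j/p,\,j}(y)\ge\Psi_j,
\]
and in particular $\Psi_{r_0}\ge-Cn$.

For $j\ge r_0$, the inequalities \eqref{eq:m1}, \eqref{eq:m2} and Corollary \ref{cor:denom} give
\[
\psi_{0,j}(y)=\min_i\bigl(\nu(\partial^iy/i!)+ij\bigr)\ge\mu_{\eps_j}(y)=\mu_{\eps_j}(x)\ge-Cnp^{-j/2}.
\]
By concavity in $t$, it follows that
\[
\Psi_{j+1}\ge p^{-1}\Psi_j-Cnp^{-j/2}.
\]
Since $p^{-1}<p^{-1/2}$, induction gives $\Psi_r\ge-Cnp^{-r/2}$.

Let $y_0$ be the $p$-adic form obtained by substituting $G_r$ for $X$ in $y$. Then $\nu_{t_r}(y_0)\ge\Psi_r$. As $q$-series,
\[
y_0-y=\sum_{i\ge1}(G_r-E_2)^i\,\partial^iy/i!,
\]
and this is divisible by $p$, by \eqref{eq:m2} and the hypothesis. By \eqref{eq:filt}, the filtration of $y\bmod p$ is at most $Cnp^{-r/2}/t_r\ll np^{r/2}$.
\end{proof}

\section{The size of the order of nilpotence}

\begin{theorem}\label{thm:main}
Let $p$ be a prime and let $N$ be prime to $p$. Let $k\ge2$ and $m\ge1$, and let $f\in S_k$ with $f\not\equiv0\pmod p$.

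{\rm(i)} One has $g_m(f)\ll m+\sqrt{mk}$.

{\rm(ii)} One has $g_m(f)\asymp m+h_m(f)$.

{\rm(iii)} One has $g_m(f)\gg m+\sqrt{w(f)}$. If moreover $k\le p^{\beta m}w(f)$ with $0\le\beta<1$, then
\[
g_m(f)\gg m+\sqrt{m\,w(f)}.
\]
The constants depend only on $p$ and $N$, and in the last inequality on $\beta$.
\end{theorem}

\begin{proof}
Write $g=g_m(f)$ and $w=w(f)$. Since $p\in J$, we have $g\ge m$.

(i) Apply Proposition \ref{prop:upper} with $\eps=\eps_0\min(1,\sqrt{m/k})$. For $T\in J^j$ it gives $\nu(Tf)\ge\eps j-Cm$. So $g\ll m/\eps\ll m+\sqrt{mk}$.

(ii) By \eqref{eq:fd}, an operator kills $f$ modulo $p^m$ if and only if it kills every $f_d$ modulo $p^m$. Each $f_d$ is congruent to some $\theta^sx$, with $x\in\cF_{h_m(f)}$ and $\nu(x)\ge0$. By Corollary \ref{cor:denom}, $\nu(T\theta^sx)\ge\eps_0j-Ch_m(f)$ for $T\in J^j$. So $g\ll m+h_m(f)$.

Conversely, Proposition \ref{prop:dense} gives $n\ge2$, of the same parity as $k$, with $n\ll g$ and $\fa_n\subset\mathfrak J^g$. We show that $h_m(f)\le n$; for this we may assume $n<k$. The linear form $T\mapsto a_1(Tf_d)\bmod p^m$ on $\T_k$ vanishes on $J^g\T_k$, so it factors through $\T_n$. As $\T_n$ is free over $\Z_p$, it lifts to a linear form $\T_n\to\Z_p$. By \eqref{eq:dual}, this lift is an element $x\in\cF_n$ with $\theta^{(k-n)/2}x\equiv f_d\pmod{p^m}$.

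(iii) Choose $d$ such that $f_d\bmod p$ has filtration $w$. By (ii), there is $x\in\cF_n$ with $n\ll g$ and $\nu(x)\ge0$ such that $y=\theta^{(k-n)/2}x$ is congruent to $f_d$ modulo $p^m$. For $r\ge r_0+2$, consider the concave non-increasing function
\[
\phi_r(\eps)=\mu_\eps(\Omega y)+r.
\]
By \eqref{eq:m1} and Corollary \ref{cor:denom},
\begin{equation}\label{eq:far}
\phi_r(\eps_{r-2})\ge5-Cgp^{-r/2}.
\end{equation}
By Proposition \ref{prop:elim},
\begin{equation}\label{eq:goal}
\phi_r(\eps_r)\ge4\quad\Longrightarrow\quad w\ll gp^{r/2}.
\end{equation}
First take $r$ with $p^{r/2}\asymp g$ such that the right side of \eqref{eq:far} is at least $4$. Then \eqref{eq:goal} gives $w\ll g^2$. This is the first assertion.

Now suppose that $k\le p^{\beta m}w$, and let constants depend on $\beta$. By the first assertion we may assume that $m$ is large. Since $w\ll k$ and $g\ge m$, we may also assume that $m\le k$. Then $g\ll\sqrt{mk}$ by (i).

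Put $z=y-f_d\in\cF_k$. We have $\nu(z)\ge m$. Since $f_d$ is a modular form, $\Omega f_d=0$, and so $\Omega z=\Omega y$. For $\eps=\eps_0\sqrt{m/k}$, Proposition \ref{prop:upper} and Corollary \ref{cor:denom} give
\[
\mu_\eps(f_d)\ge\mu_\eps(f)\ge-Cm,\qquad\mu_\eps(y)\ge-Cg\eps\ge-Cm.
\]
By concavity, $\mu_{\eps'}(z)\ge\frac{1+\beta}2m$ for $\eps'=c\sqrt{m/k}$. Proposition \ref{prop:omega} then yields
\begin{equation}\label{eq:near}
\phi_r(0)=\nu(\Omega z)+r\ge\frac{1+\beta}2\,m-\log(k/m)+r-C.
\end{equation}

Let $A$ be a large constant, and let $r$ be the least integer such that
\[
p^r\ge\max(A^2g^2/m^2,\ w/m).
\]
Since $g\ge m$, we have $r\ge r_0+2$. As $\log(k/w)\le\beta m$, the inequalities \eqref{eq:near} and \eqref{eq:far} give
\[
\phi_r(0)\ge\frac{1-\beta}2\,m-C,\qquad\phi_r(\eps_{r-2})\ge-\frac{Cm}A,
\]
with $C$ independent of $A$. Since $\eps_r\le\eps_{r-2}/2$, the number $\phi_r(\eps_r)$ is at least the mean of these two bounds. This mean is $\ge4$ when $A$ and $m$ are large. By \eqref{eq:goal},
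\[
w\ll\max\bigl(g^2/m,\ g\sqrt{w/m}\bigr),
\]
and in both cases $g\gg\sqrt{mw}$.
\end{proof}

\begin{corollary}\label{cor:delta}
Let $\delta>0$. If $w(f)\ge\delta k$, then $g_m(f)\asymp m+\sqrt{mk}$ for all $m\ge1$, with constants depending on $p$, $N$ and $\delta$. In particular, for $N=1$ and $p\nmid d$,
\[
g_m(\Delta^d)\asymp m+\sqrt{md}.
\]
For $p=2$ this is \eqref{eq:intro}.
\end{corollary}

\begin{proof}
The upper bound is (i). If $p^{m/2}\ge1/\delta$, use the second part of (iii) with $\beta=1/2$. For the finitely many other $m$, use the first part.

If $p\nmid d$, then $(\Delta^d)^\flat=q^d+\cdots$. A non-zero form of weight $a$ on $X_1(N')_{\F_p}$ has $\ll a$ zeros. Hence $w(\Delta^d)\gg d$.
\end{proof}

\begin{corollary}
If $S_k\ne0$, the least $g$ with $J^gS_k\subset p^mS_k$ is $\asymp m+\sqrt{mk}$, uniformly in $k$ and $m$.
\end{corollary}

\begin{proof}
Only the lower bound for large $k$ remains to be proved. Fix $f_0\in S_{k_0}$, with $k_0\equiv k\pmod2$, whose reduction is non-zero and has order $d_0$ at infinity. Choose $d=k/12+O(1)$ with $d+d_0$ prime to $Np$, and $a,b\ge0$, such that $f=f_0\Delta^dE_4^aE_6^b$ has weight $k$. Then $f^\flat\bmod p$ has order $d+d_0$ at infinity. So $w(f)\gg k$, and Corollary \ref{cor:delta} applies.
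\end{proof}

\noindent\emph{Remark.} Some bound on $k$ is necessary in the second part of (iii). Take $p=2$, $N=1$ and $d$ odd. By (i) and (ii) with $m=1$, we have $\Delta^d\equiv\theta^sx\pmod2$ with $x\in\cF_n$ and $n\ll\sqrt d$. The series $\theta^sx$ is a $2$-adic modular form of level $1$ without constant term \cite{S1}. So it is congruent modulo $2^m$ to a cusp form $f$ of large weight. Then $w(f)\gg d$, whereas $g_m(f)\ll m+\sqrt d$ by Corollary \ref{cor:denom}.

\end{document}
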